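\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\newtheorem*{nthm}{Theorem}
\newtheorem*{nprop}{Proposition}
\newtheorem*{nlem}{Lemma}
\newtheorem*{ncor}{Corollary}
\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1.} }
\newcommand{\spoint}{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} }
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\zee}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\ov}[1]{\overline{#1}}
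\newcommand{\g}{\mathbf{g}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tD}{\widetilde{\mathfrak{D}}}
\newcommand{\tm}{\widetilde{\mathfrak{m}}}

\begin{document}

\title[Whittaker functions and affine multiple Dirichlet series]{Whittaker Functions on Metaplectic Loop Groups and Affine Multiple Dirichlet Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the axiomatic multiple Dirichlet series attached to a simply-laced affine root system and a character of order $n$ through the unramified Whittaker function on an $n$-fold cover of a $p$-adic loop group. The two differ by a new product over imaginary roots, which is governed by the eigenvalues of the Coxeter element.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\spoint The Casselman--Shalika formula has been extended to $p$-adic loop groups by Patnaik \cite{pat}, and to metaplectic covers of Kac--Moody groups by Patnaik and Pusk\'as \cite{pp}. A principal reason for seeking such formulas lies in the theory of multiple Dirichlet series. For a finite root system, the local parts of these series are metaplectic Whittaker functions. Higher moments of $L$-functions, however, lead to infinite root systems, and there the functional equations no longer determine the series. Diaconu and Pa\c{s}ol \cite{dp}, Whitehead \cite{wh1} and, in general, Sawin \cite{saw} singled out one series by axioms, chief among them a local-to-global principle over $\Fq(T)$. This \emph{axiomatic series} is constructed from intersection cohomology and comes with no formula.

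It has been expected that Whittaker functions should supply one. But \cite[\S1.1]{pp} records a discrepancy along the imaginary roots, found in examples by Diaconu and Whitehead, and raises the problem of understanding it. We solve this problem in simply-laced affine type.

\begin{nthm}[see Theorem \ref{main}]
Let $R$ be an untwisted affine root system with minimal imaginary root $\delta$, whose underlying finite root system is simply-laced with exponents $m_1,\dots,m_\ell$ and Coxeter number $h$. Let $n\ge2$, with $n\geq 3$ if $\ell=1$, and let $q\equiv1$ modulo $4$ and modulo $2n$. Let $\W$ be the unramified Whittaker function on the $n$-fold cover of the corresponding loop group, over a local field with residue field $\Fq$. Let $\Z$ be the local part of the axiomatic series of order $n$. Then
\begin{equation}\label{intro}
\W(1)=\tm\;\mf{k}\prod_{\alpha\in R_+}(1-q^{-1}e^{-n\alpha})^{m(\alpha)}\;\Z,
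\end{equation}
where $\tm$ is the correction factor of the Casselman--Shalika formula and
\begin{equation}\label{k}
\mf{k}=\prod_{i=1}^{\ell}\ \prod_{\substack{k\ge1\\ k/n-m_i/h\,\in\,\zee}}\big(1-\epsilon_{i,k}\,q^{-1}e^{-k\delta}\big).
\end{equation}
The $\epsilon_{i,k}$ are monomials in $q$ and Gauss sums, of absolute value $1$. They all equal $1$ in type $A$, and in every type if $n$ is odd or $\gcd(n,h)\le2$.
\end{nthm}

For a finite root system, \eqref{intro} holds with $\tm=\mf{k}=1$. The factor $\tm$ is a series in $e^{-n\delta}$. The new factor $\mf{k}$ involves only multiples of $\delta$ which are \emph{not} roots of the metaplectic root system $nR$. It is trivial exactly when no eigenvalue of the Coxeter element is an $n$-th root of unity. For $n=2$ it is
\[
\mf{k}=\prod_{k\text{ odd}}(1-q^{-1}e^{-k\delta})^{r},\qquad
r=\begin{cases}0&\text{for } A_{2j},\ E_6,\ E_8,\\ 1&\text{for } A_{2j+1},\ D_{2j+1},\ E_7,\\ 2&\text{for } D_{2j}.\end{cases}
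\]
In types $D$ and $E$ with $n$ even and $\gcd(n,h)>2$, we determine the $\epsilon_{i,k}$ only up to the description in Lemma \ref{eps}.

As $\W(1)$ is an explicit sum over the Weyl group, the theorem gives a formula for the global series over $\Fq(T)$. It also gives its meromorphic continuation to $|e^{-\delta}|<1$, with no lower bound on $q$ (Corollary \ref{global}).

\spoint The closest earlier results concern $n=2$. Whitehead \cite{wh2} evaluated a residue which determines the series in affine type $A$. Diaconu, Pa\c{s}ol and Popa \cite{dpp} found the formula for $D_4^{(1)}$, the case of the fourth moment of quadratic $L$-functions, by means of an additional functional equation. The Weyl group averages which occur here go back to Chinta and Gunnells \cite{cg}. They were carried over to Kac--Moody root systems by Lee and Zhang \cite{lz}; see also the decomposition theorem of Popa and Walsh \cite{pw}. Sawin and Whitehead \cite{sw} proved the functional equations of the axiomatic series, which we use, and related it to the cohomology of Nichols algebras.

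\spoint The functional equations reduce \eqref{intro} to the evaluation of one constant term. To carry this out we use the equivalence of Kapranov and Schechtman \cite{ks}, a development of \cite{bfs}, between braided Hopf algebras and factorizable sheaves. Under it, $\Z$ is the trace of Frobenius on the homology of a Nichols algebra $\mf{B}$. We compare $\mf{B}$ with the positive part $U$ of Lusztig's quantum affine algebra at a root of unity. The two differ by a central and a cocentral extension, and these contribute $\mf{k}$ and a Weyl denominator respectively. The constant term is then given by a vanishing theorem: $U$ has no homology in imaginary degrees (Theorem \ref{kempf}).

In finite type, the idea of comparing the factorizable sheaves of several forms of the quantum group is due to Gaitsgory and Lysenko \cite{gl}, and the link with $p$-adic Whittaker functions is studied in \cite{bp}. Our vanishing theorem is an analogue of Kempf's at level zero. We borrow from Woodcock \cite{wo} and Ryom-Hansen \cite{rh} the idea of deducing such statements from Kashiwara's work on Demazure modules. That quantum affine algebras behave differently where the quantum Cartan matrix degenerates is familiar from \cite{bk,cj}.

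\section{Notations and Whittaker Functions}

\tpoint{Affine root systems} We keep the hypotheses of the introduction, and identify roots with coroots. Let $\alpha_1,\dots,\alpha_{\ell+1}$ be the simple roots. The first $\ell$ of them generate the finite root system $R_o$, with root lattice $Q_o$ and Weyl group $W_o$. Write $Q\supset Q_+$ for the affine root lattice and its positive cone, $\Lambda$ for the weight lattice, $W$ for the Weyl group, $s_i$ for its generators and $l(w)$ for the length. The invariant form has $(\alpha_i,\alpha_i)=2$. We fix $\rho$ with $(\rho,\alpha_i)=1$, so that $|\beta|=(\rho,\beta)$ is the height of $\beta\in Q$ and $|\delta|=h$. The multiplicity $m(\alpha)$ is $1$ for real roots and $\ell$ for imaginary ones. Put
\[
\mf{D}=\prod_{\alpha\in R_+}(1-e^{-\alpha})^{m(\alpha)},\quad
\tD=\prod_{\alpha\in R_+}(1-e^{-n\alpha})^{m(\alpha)},\quad
\tD_q=\prod_{\alpha\in R_+}(1-q^{-1}e^{-n\alpha})^{m(\alpha)}.
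\]

\tpoint{Coefficients} Fix a character $\chi$ of $\Fq^*$ of order $n$ and a non-trivial additive character $\psi$. Note that $\chi(-1)=1$. For $a\in\zee/n$ set
\[
\g_a=-q^{-1}\sum_{x\in\Fq^*}\chi(x)^a\psi(x),\qquad\text{so that}\quad \g_0=q^{-1},\qquad \g_a\g_{-a}=q^{-1}\quad(a\neq0).
\]
On passing to the extension of $\Fq$ of degree $d$, both $q$ and $\g_a$ are raised to the power $d$. To treat all extensions at once, we take coefficients in the group ring $\zee[\C^*]$ and regard $q$, $\g_a$ and all Frobenius eigenvalues as elements of $\C^*$. An identity in this ring is equivalent to the family of numerical identities obtained from $c\mapsto c^d$, $d\ge1$. A bar denotes the involution induced by $c\mapsto c/|c|^2$.

A \emph{series} is a formal sum $\sum c_\lambda e^\lambda$ supported in finitely many cones $\lambda-Q_+$. Its \emph{constant term} $\ct(f)$ is the part supported on $\zee\delta$. A formal sum is \emph{$i$-finite} if its support meets each coset of $\zee\alpha_i$ in a finite set. An operator is $i$-finite if its values on all $e^\lambda$ are.

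\tpoint{The Casselman--Shalika formula} Fix $i$ and write $y=e^{-n\alpha_i}$. Given $\lambda$, let $a\in\{1,\dots,n\}$ be congruent to $(\lambda+\rho,\alpha_i)$ modulo $n$. The Chinta--Gunnells action of $W$ (see \cite{cg,lz,pp}) is given by
\begin{equation}\label{cg}
s_i\star e^\lambda=e^{s_i\lambda}\,\frac{(1-q^{-1})e^{(a-1)\alpha_i}+\g_a(1-y)e^{(n-1)\alpha_i}}{1-q^{-1}y}.
\end{equation}
It is semilinear over rational functions in the $e^{n\nu}$, $\nu\in\Lambda$, on which $W$ acts in the usual way. Set
\[
\N=\sum_{w\in W}\N_w,\qquad \N_w=(-1)^{l(w)}e^{n(w\rho-\rho)}\,(w\star1).
\]
Then $\N_{s_iw}=-y\,(s_i\star\N_w)$. By induction, $\N_w$ is a sum of $2^{l(w)}$ expressions
\begin{equation}\label{shape}
\pm\, e^{w\rho-\rho}\prod_{\beta\in R_+\cap wR_-}\frac{p_\beta}{1-q^{-1}e^{-n\beta}},
\end{equation}
where $p_\beta$ is either $\g_a(1-e^{-n\beta})$ or $(1-q^{-1})e^{-r\beta}$ with $0\le r<n$. In particular $\N$ is a series. Consider the $n$-fold cover defined by the quadratic form with value $1$ on the simple coroots, with $\chi$ and $\psi$ induced by its defining data. The formula of Patnaik and Pusk\'as \cite{pp} reads
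\begin{equation}\label{cs}
\W(1)=\tm\;\tD_q\;\N/\tD .
\end{equation}

\tpoint{Invariant series}\label{inv} With $a$ as above, define three operators by
\[
\sigma_i e^\lambda=\g_a e^{\lambda-a\alpha_i},\qquad
\tau_i e^\lambda=\g_a e^{s_i\lambda+(n-1)\alpha_i},\qquad
\ms{r}_ie^\lambda=e^{s_i\lambda+(a-1)\alpha_i},
\]
except that for $a=n$ the coefficient $\g_a$ is replaced by $0$ in $\sigma_i$ and by $1$ in $\tau_i$. The operator $\ms{r}_i$ fixes $e^\lambda$ if $0\le(\lambda,\alpha_i)<n$, and $\ms{r}_i(e^{n\nu}f)=e^{ns_i\nu}\ms{r}_if$. Put $\ms{S}_i=1+\sigma_i$, so that $\ov{\ms{S}}_i=1+q\sigma_i$. For $a\ne n$ we have $\sigma_i^2e^\lambda=q^{-1}ye^\lambda$. A direct computation gives
\begin{equation}\label{rS}
\ms{r}_i\ms{S}_i\,e^\lambda=\ov{\ms{S}}_i\tau_i\,e^\lambda=\ms{S}_i(s_i\star e^\lambda).
\end{equation}
Accordingly, we call a series $f$ \emph{invariant} if $\ms{S}_if$ is fixed by $\ms{r}_i$ for every $i$. This is the formal version of invariance under \eqref{cg}.

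\begin{nlem} If $f$ is invariant and supported in $-Q_+$, then $\tD f=\ct(\tD f)\,\N$. \end{nlem}

\begin{proof}
We first check that $\N/\tD$ is invariant. Write $\tD=(1-y)\mf{D}'$, where $1/\mf{D}'$ is $i$-finite and fixed by $s_i$. If $s_iw>w$, then $u=\ms{S}_i\N_w/\mf{D}'$ is $i$-finite by \eqref{shape}. By \eqref{rS},
\[
\ms{S}_i(\N_w+\N_{s_iw})/\tD=(u-y\,\ms{r}_iu)/(1-y),
\]
and this divided difference is $i$-finite and fixed by $\ms{r}_i$.

For $w\ne1$, the element $w^{-1}$ carries the support of $\N_w$ from $-Q_+$ into $Q_+\setminus\{0\}$. So this support misses $\zee\delta$, and $\ct(\N)=1$. Thus $f'=f-\ct(\tD f)\N/\tD$ is invariant and $\ct(\tD f')=0$. Suppose $\mu$ is maximal in the support of $f'$. Then it is maximal in the support of each $\ms{S}_if'$, so $\ms{r}_i$ cannot raise it, and $(\mu,\alpha_i)\ge0$ for all $i$. This forces $\mu\in\zee\delta$, contrary to $\ct(\tD f')=0$.
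\end{proof}

\section{The Axiomatic Series}

\tpoint{Basic definitions} \'Etale sheaves have coefficients in $\ov{\mathbb{Q}}_{p'}\cong\C$ for a prime $p'\nmid q$. For $\beta=\sum b_i\alpha_i\in Q_+$, let $X_\beta$ be the affine space of tuples $f=(f_i)$ of monic polynomials with $\deg f_i=b_i$. We also think of $f$ as a divisor on the line with multiplicities in $Q_+$. The \emph{main diagonal} consists of the divisors supported at one point, and the \emph{origin} is the one supported at $0$. For $\lambda\in\Lambda$ put
\[
F^\lambda(f)=\prod_i f_i(0)^{-(\lambda,\alpha_i)}\prod_i\Disc(f_i)\prod_{i<j}\Res(f_i,f_j)^{(\alpha_i,\alpha_j)}.
\]
Let $\mc{L}_\chi$ be the Kummer sheaf, and let $\mathrm{sgn}$ be the sign local system on the locus of distinct non-zero roots. Let $\mc{B}^\lambda_\beta$ be the intermediate extension of $(F^\lambda)^*\mc{L}_\chi\otimes\mathrm{sgn}\,[\,|\beta|\,]$ to $X_\beta$. Up to the sign $(-1)^{|\beta|}$, the trace function of $\mc{B}^0_\beta$ is the coefficient $a(f)$ of the axiomatic series \cite{saw}.

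\emph{Frobenius eigenvalues attached to $X_\beta$ will always be normalized by multiplying them by $\g_1^{|\beta|}$.} Write $[H]$ for the alternating sum of the normalized eigenvalues on a complex $H$, and define
\[
\Z_\lambda=\sum_\beta\,[(\mc{B}^\lambda_\beta)_0]\,e^{\lambda-\beta},\qquad \Z=\Z_0,\qquad
\Z^{gl}=\sum_\beta\,[R\Gamma_c(X_\beta,\mc{B}^0_\beta)]\,e^{-\beta}.
\]
In the variables $x_i=-\g_1e^{-\alpha_i}$, the series $\Z^{gl}$ is the global series $\sum_f a(f)\prod x_i^{\deg f_i}$, and $\Z$ is its part at the prime $T$. The $\Z_\lambda$ arise in the same way from an axiomatic series with one more polynomial, which is set equal to $T$.

\tpoint{Known properties}\label{known} We use three facts.
\begin{enumerate}
\item[(P1)] The normalized eigenvalues on $H^{-j}(\mc{B}^\lambda_\beta)_0$ have absolute value $q^{-j/2}$, and $j\ge1$ if $\beta\neq0$. In particular no cancellation occurs in $\Z_\lambda$.
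\item[(P2)] We have $[R\Gamma_c(X_\beta,\mc{B}^\lambda_\beta)]=\ov{[(\mc{B}^\lambda_\beta)_0]}$. In particular $\Z^{gl}=\ov{\Z}$.
\item[(P3)] The part of $\Z_\lambda$ supported on $\lambda+\zee\alpha_i$ is $\ms{S}_i^{-1}e^\lambda$. If $0\le(\lambda,\alpha_i)<n$, then $\ms{S}_i\Z_\lambda$ is fixed by $\ms{r}_i$.
\end{enumerate}
Scaling contracts $X_\beta$ to the origin, so the stalk there is $R\Gamma(X_\beta,\mc{B}_\beta^\lambda)$. Purity and Verdier duality then give (P1) and (P2), as in \cite{saw}. Property (P3) consists of the rank one evaluation and the local functional equation of Kubota type from \cite[\S\S2, 3]{sw}, written in our variables. That equation is the one satisfied by the local parts of Kubota's series, namely invariance under \eqref{cg}. Here we use $0\le-(\alpha_i,\alpha_j)<n$ for $i\ne j$.

By (P3), $\Z$ is invariant. For a finite root system, the argument of Lemma \ref{inv} would now give $\tD\Z=\N$. In the affine case it remains to compute $\ct(\tD\Z)$.

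\section{Quantum Affine Algebras at Roots of Unity}

\subsection*{Three Hopf algebras}

\spoint Choose $\zeta\in\C^*$ such that $\zeta^2$ has order $n$ and $\zeta^{n^2}=1$. Let $\mc{V}$ be the category of $Q$-graded vector spaces with braiding $\zeta^{(\beta,\gamma)}$. A \emph{Hopf algebra} will mean a Hopf algebra $A$ in $\mc{V}$, graded by $Q_+$, with $A_0=\C$ and finite-dimensional components. We write $\ch A=\sum\dim A_\beta\,e^{-\beta}$. By the Milnor--Moore argument, $A$ is free over any Hopf subalgebra and cofree over any Hopf quotient. We call $C$ \emph{transparent} if its degrees all lie in $nQ$, or all lie in $\zee\delta$. In that case $C\otimes A$ is again a Hopf algebra.

Let $\mathbf{U}$ be Lusztig's divided power form of the quantum affine algebra \cite{lus}, specialized at $\zeta$. Its positive part $U=U^+$ is a Hopf algebra with $\ch U=1/\mf{D}$, generated by the $E_i^{(m)}$. Let $\mf{u}\subset U$ be the subalgebra generated by the $E_i$. The Nichols algebra $\mf{B}$ is the quotient of $\mf{u}$ by the radical of the Hopf pairing.

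Let $\mf{n}$ be the positive part of the affine Lie algebra, with its grading multiplied by $n$. The quantum Frobenius map $\mathrm{Fr}:U\to U(\mf{n})$ sends $E_i^{(m)}$ to $e_i^{(m/n)}$ if $n\mid m$, and to $0$ otherwise (\cite[Ch.~35]{lus}; see \cite{mcg} for an arbitrary Cartan datum). It is cocentral. Indeed, $(1\otimes\mathrm{Fr})\Delta$ and the braided flip of $(\mathrm{Fr}\otimes1)\Delta$ are algebra maps which agree on the $E_i^{(m)}$.

\tpoint{PBW bases}\label{pbw} Let $z$ be the quantum parameter and $\mc{A}$ the local ring of $\C[z]$ at $\zeta$. There are root vectors $E_\gamma$ for the positive real roots $\gamma$, and $E_{k\delta,i}$ for $k\ge1$, $1\le i\le\ell$, with the following properties.
\begin{enumerate}
\item[(i)] The ordered monomials in the $E_\gamma^{(c)}$ and $E_{k\delta,i}/[k]$ form a basis of Lusztig's form over $\mc{A}$ (\cite[Theorem 2]{bcp}, using $\mathbb{Q}\subset\mc{A}$).
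\item[(ii)] Pair the ordered monomials in the $E_\gamma$ and $E_{k\delta,i}$ with their negative counterparts. Up to units of $\mc{A}$, the resulting form is a tensor product. Each real root contributes the diagonal form $([c]!)_{c\ge0}$. Each $k$ contributes the symmetric algebra on the form $([k(\alpha_i,\alpha_j)])_{i,j\le\ell}$ (see \cite{dam}).
\item[(iii)] All root vectors lie in the $\mc{A}$-algebra generated by the $E_i$.
\end{enumerate}
To see (iii), note that $[-(\alpha_i,\alpha_j)]!$ is a unit for $i\neq j$. So the braid group preserves the integral form without divided powers, which has a triangular decomposition. This covers the real root vectors, and the $E_{k\delta,i}$ are by definition polynomials in these over $\mc{A}$.

Let $d_k$ be the number of $i$ with $k/n-m_i/h\in\zee$.

\begin{nprop}
\begin{enumerate}
\item The primitive elements of $U$ lie in the degrees $\alpha_i$ and $k\delta$.
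\item The algebra $\mf{u}$ is the algebra of coinvariants of $\mathrm{Fr}$.
\item There are Hopf algebras $\mf{u}=\mf{u}_0\to\mf{u}_1\to\cdots$ with limit $\mf{B}$, such that $\mf{u}_k=\mf{u}_{k-1}/V_k\mf{u}_{k-1}$. Here $V_k$ is the kernel of $\mf{u}_{k-1}\to\mf{B}$ in degree $k\delta$. It has dimension $d_k$ and consists of central primitive elements.
\end{enumerate}
\end{nprop}

\begin{proof}
By (i) and (ii), the graded dual of $U$ is generated by real root vectors and elements of imaginary degree. With (iii) this gives (1).

The coinvariants of $\mathrm{Fr}$ contain $\mf{u}$ and have character $\tD/\mf{D}$. Consider the monomials in which each $E_\gamma$ has exponent less than $n$ and no $E_{k\delta,i}$ with $n\mid k$ occurs. They lie in $\mf{u}$ by (iii), are independent by (i), and are counted by $\tD/\mf{D}$. So they form a basis of $\mf{u}$, and (2) follows.

For $n\nmid k$, the matrix in (ii) is a non-zero multiple of $\zeta^k+\zeta^{-k}-M$, where $M$ is the adjacency matrix of the finite Dynkin diagram. The eigenvalues of $M$ are the $2\cos(\pi m_i/h)$. Hence the corank is the multiplicity of $\zeta^{2k}$ as an eigenvalue of the Coxeter element, which is $d_k$. Taking the rank of the pairing on our basis, we find
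\[
\ch\mf{u}=\ch\mf{B}\cdot\prod_{j\ge1}(1-e^{-j\delta})^{-d_j}.
\]
Suppose $\mf{u}_{k-1}$ has been constructed and satisfies this identity with the product taken over $j\ge k$. The kernel $J$ of $\mf{u}_{k-1}\to\mf{B}$ then vanishes below $k\delta$, and has dimension $d_k$ in each of the degrees $k\delta$ and $k\delta+\alpha_i$. As $J$ is a coideal, every $x\in V_k=J_{k\delta}$ is primitive. The coproduct of $xE_i$ has the component $x\otimes E_i$. So $V_kE_i$ is all of $J_{k\delta+\alpha_i}$, and it contains no non-zero primitive element. But $xE_i-E_ix$ is primitive, so $x$ is central. Thus $V_k$ generates a central Hopf subalgebra $\Sym V_k$, and by freeness $\mf{u}_k$ has the required character.
\end{proof}

\subsection*{A vanishing theorem}

\spoint\label{demaz} We work with $\Lambda$-graded $\mathbf{U}$-modules which are \emph{integrable}: each vector is killed by $E_i^{(m)}$ and $F_i^{(m)}$ for large $m$. For dominant $\nu$, let $V(\nu)$ and $V^-(\nu)$ be the Weyl modules of highest weight $\nu$ and of lowest weight $-\nu$. Let $\mathbf{U}_i$ be the $i$-th copy of quantum $\mf{sl}_2$, with positive part $U_i=\C[E_i]/(E_i^n)\otimes\C[E_i^{(n)}]$. Fix $\mu\in\zee\delta$ and put
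\[
T^\pm_j(M)=\Tor_j^{U^\pm}(\C,M)_\mu .
\]

\begin{nlem} If $M$ is integrable, the inclusion of the highest weight line induces isomorphisms $T^+_j(M\otimes\C_\nu)\cong T^+_j(M\otimes V(\nu))$. \end{nlem}

\begin{proof}
\emph{Step 1.} If $M'$ is an integrable $\mathbf{U}_i$-module, then $\Tor^{U_i}_*(\C,M')$ vanishes in weight $1$. It suffices to treat the simple module of highest weight $m=m'+nm''$, with $0\le m'<n$. As a $U_i$-module it is $U_i/(E_i^{m'+1},(E_i^{(n)})^{m''+1})$, generated in weight $-m$. The weights of $\Tor$ are therefore congruent to $-m'$ or $m'+2$ modulo $n$. They can be congruent to $1$ only if $m'=n-1$, and in that case the only weights are $-m$ and $m+2$.

\emph{Step 2.} Let $\Delta(m)$ be the Weyl module of $\mathbf{U}_i$. Over the positive Borel subalgebra we have $\Delta(m)/\C_m\cong\Delta(m-1)\otimes\C_{-1}$. By Step 1, $\Tor_*^{U_i}(\C,M'\otimes\Delta(m)/\C_m)$ vanishes in weight $0$ for every integrable $M'$.

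\emph{Step 3.} The module $V(\nu)$ is the union of a chain of Demazure modules which starts at $\C_\nu$ and has steps $V_w\subset V_{s_iw}$. So it suffices to show that $T^+_*(M\otimes N)=0$ for $N=V_{s_iw}/V_w$. By \cite[\S3]{kas}, both Demazure modules are spanned by parts of the canonical basis. Moreover the basis of $V_{s_iw}$ is a union of $i$-strings, each of which either lies in $V_w$ or meets it in its highest element only. Filter by the length of the strings, as in \cite[\S27.2]{lus}. This exhibits $N$, over $U_i$, as an iterated extension of modules $\Delta(m)/\C_m$.

The projection of the positive Borel subalgebra of $\mathbf{U}$ onto that of $\mathbf{U}_i$ gives a smash product decomposition $U=U'\#U_i$, where $U'$ is the algebra of coinvariants. Over $\C(z)$, the algebra $U'$ is generated by the $\ad(E_i^{(m)})E_j$, $j\ne i$, and so is an integrable module under the adjoint action of $\mathbf{U}_i$. This remains true over $\mc{A}$ and at $\zeta$, because the adjoint action preserves Lusztig's form. Now $\C\otimes^L_U(M\otimes N)$ is obtained by applying $\C\otimes^L_{U_i}$ to the bar complex for $U'$. The terms of that complex are $(U')^{\otimes p}\otimes M\otimes N$. Since $(\mu,\alpha_i)=0$, Step 2 shows that none of them contributes in weight $\mu$.
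\end{proof}

\spoint\label{kempf} The following statement is the source of our constant term identity.

\begin{nthm} We have $\Tor_j^U(\C,\C)_{k\delta}=0$ for all $j\ge0$ and $k\ge1$. \end{nthm}

\begin{proof}
Take $\mu=k\delta$. Both $T^+_*$ and $T^-_*$ are homological $\delta$-functors on the category of integrable modules. A functional of weight zero on an integrable $\mathbf{U}_i$-module is invariant as soon as it is invariant under one Borel subalgebra. Hence $T_0^+=T_0^-$.

By \cite[\S31.2]{lus}, a vector of weight $\lambda$ in an integrable module lies in the image of a map from $P=V^-(\nu)\otimes V(\lambda+\nu)$, for every sufficiently dominant $\nu$. By Lemma \ref{demaz}, $T^+_j(P)=T_j^+(V^-(\nu)\otimes\C_{\lambda+\nu})$. For $\nu$ large, the last module agrees, in all weights between $\lambda$ and $\mu$, with the free $U$-module on one generator of weight $\lambda$. So $T_j^+(P)=0$ for $j>0$. The Chevalley involution exchanges $P$ with $V^-(\lambda+\nu)\otimes V(\nu)$, so likewise $T^-_j(P)=0$ for $j>0$ and $\nu$ large.

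Both functors commute with direct sums, so both are coeffaceable, hence universal. Therefore $T^+_j\cong T_j^-$ for all $j$. Finally $T_j^-(\C)=0$, since the weights of $U^-$ lie in $-Q_+$.
\end{proof}

\section{The Constant Term Identity}

\subsection*{Factorizable sheaves}

\spoint Let $K$ be the fraction field of the Witt vectors of $\Fq$. Identify $\ov{K}$ with $\C$, and let $\phi\in\mathrm{Gal}(\ov K/K)$ lift the geometric Frobenius. In this section $X_\beta$ is taken over $\ov{K}$, and $\zeta^2$ is the monodromy of $\mc{L}_\chi$. For disjoint divisors $D,D'$ put
\[
\langle D,D'\rangle=F^0(D+D')/F^0(D)F^0(D').
\]
This is a symmetric, bimultiplicative, invertible function. A \emph{factorizable sheaf} is a family of perverse sheaves $\mc{F}_\beta$ on the $X_\beta$, smooth along the stratification by multiplicities, with $\mc{F}_0=\C$. It is equipped, on the locus of disjoint pairs, with associative and commutative isomorphisms
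\[
\mathrm{add}^*\mc{F}_{\beta+\gamma}\cong(\mc{F}_\beta\boxtimes\mc{F}_\gamma)\otimes\langle\, ,\rangle^*\mc{L}_\chi.
\]
By factorization, the simple constituents come from local systems with finite monodromy. So we may use the \'etale or the classical topology.

Choose a branch of $\langle D,D'\rangle^{1/n}$ for $D$ to the left of $D'$, and record the $Q_+$-multiplicities as a grading. Our objects then become the $\mc{V}$-valued factorizable sheaves of Kapranov and Schechtman, whose main results are as follows.

\begin{nthm}[{\cite[\S3]{ks}}]
There is an equivalence $A\mapsto\mc{F}(A)$ from Hopf algebras to factorizable sheaves with these properties.
\begin{enumerate}
\item $A_\beta=\Phi(\mc{F}(A)_\beta)$ for an exact functor $\Phi$, which sends a constant sheaf $V[1]$ on the main diagonal to $V$.
\item The stalk of $\mc{F}(A)_\beta$ at the origin has $H^{-j}=\Tor_j^A(\C,\C)_\beta$. Verdier duality corresponds to graded duality.
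\item The tensor algebra on the $E_i$ corresponds to the extension by zero of $\mc{B}^0_\beta$ from the open stratum, and $\mc{F}(\mf{B})_\beta=\mc{B}^0_\beta$.
\end{enumerate}
\end{nthm}

By (2), the largest subobject of $\mc{F}(A)_\beta$ supported on the main diagonal corresponds to the primitive elements of $A_\beta$. The largest such quotient corresponds to the indecomposables.

\tpoint{Frobenius structures} A \emph{Frobenius structure} on $A$ is an isomorphism $\phi^*\mc{F}(A)\cong\mc{F}(A)$ of factorizable sheaves. Given one, $\phi$ acts on the stalks at the origin, and we set
\[
Z(A)=\sum_\beta\,[(\mc{F}(A)_\beta)_0]\,e^{-\beta}.
\]
A morphism respects Frobenius structures as soon as it does so in the degrees which generate its source. Indeed, its conjugate by $\phi$ is a second morphism with the same values on generators.

The algebra $\mf{B}$ has a natural Frobenius structure, and
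\begin{equation}\label{spec} Z(\mf{B})=\Z. \end{equation}
To see this, order the roots of the $f_i$. The diagonals then form an arrangement with a relative normal crossings resolution over the Witt vectors, and our local system is tame. So its $!$- and $*$-extensions are locally acyclic and commute with base change. Vanishing cycles are exact on perverse sheaves, so the same holds for the image of the first in the second.

\tpoint{Multiplicativity}\label{mult}

\begin{nprop} Let $A$ and $C$ have Frobenius structures, with $C$ transparent.
\begin{enumerate}
\item If $C\to A$ is a central inclusion respecting them, then $A'=A/C_+A$ inherits a Frobenius structure and $Z(A)=Z(C)Z(A')$.
\item The same holds if $A\to C$ is a cocentral surjection respecting them and $A'$ is the algebra of coinvariants.
\item Let $\beta\in nQ\cup\zee\delta$, and let $V\subset A_\beta$ be a $\phi$-stable space of central primitive elements. Then $A/VA$ inherits a Frobenius structure, and $Z(A)=Z(A/VA)\prod_c(1-ce^{-\beta})$, where $c$ runs over the normalized eigenvalues on $V$.
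\end{enumerate}
\end{nprop}

\begin{proof}
Write $\mc{C}=\mc{F}(C)$ and $\mc{F}=\mc{F}(A)$. The sheaf $\mc{C}$ is supported on divisors $D$ with multiplicities in $nQ$, or in $\zee\delta$. In the first case $\langle D,D'\rangle=\langle D/n,D'\rangle^n$. In the second it is a sign depending only on the degrees. In both cases it has a bimultiplicative $n$-th root over $K$, symmetric when $D'$ is of the same kind as $D$. This root makes the convolution
\[
(\mc{C}*\mc{F})_\beta=\bigoplus_\gamma\mathrm{add}_*(\mc{C}_\gamma\boxtimes\mc{F}_{\beta-\gamma})
\]
a factorizable sheaf with Frobenius structure. As $\mathrm{add}$ is finite and the origin has one preimage, $Z$ is multiplicative under convolution.

Let $H$ be the Hopf algebra of $\mc{C}*\mc{F}$. It has $C$ and $A$ as retracts, and the composites $C\to H\to A$ and $A\to H\to C$ are trivial. Multiplication and comultiplication thus give a coalgebra map $C\otimes A\to H$ and an algebra map $H\to C\otimes A$, whose composite is the identity. The Euler characteristics of the stalks are the coefficients of $1/\ch H$, so $\ch H=\ch C\ch A$. Hence $H=C\otimes A$ as a Hopf algebra.

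For (1), centrality makes the multiplications $C\otimes A\to A$ and $C\otimes C\to C$ morphisms of Hopf algebras. They respect Frobenius structures, since they are determined by their restrictions to the factors. The bar construction $C^{\otimes p}\otimes A$ is therefore a simplicial Hopf algebra with Frobenius structure. It resolves $A'$, as $A$ is free over $C$. We claim that the associated normalized complex of perverse sheaves
\[
\cdots\to\mc{C}_+*\mc{C}_+*\mc{F}\to\mc{C}_+*\mc{F}\to\mc{F}\to\mc{F}(A')\to0
\]
is exact on each $X_\beta$, where it has finitely many terms. Off the main diagonal this follows by induction on $\beta$, from factorization and the Eilenberg--Zilber theorem. Its cohomology sheaves are thus constant on the main diagonal. They are killed by $\Phi$, so they vanish. This gives the Frobenius structure on $A'$, and
\[
Z(A')=\sum_{p\ge0}(1-Z(C))^pZ(A)=Z(A)/Z(C).
\]
Part (2) is the Verdier dual statement.

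For (3), place $V[1]$ on the main diagonal of $X_\beta$, and let $\mc{C}$ be the sum of its symmetric convolution powers. This is a factorizable sheaf with Frobenius structure, with stalks $\bigwedge^mV[m]$ at the origin. Its Hopf algebra is generated by $V$ and has no other primitive elements, so it is $\Sym V$. Now apply (1).
\end{proof}

\subsection*{Comparison of the three algebras}

\spoint\label{frobU} We must first provide $U$ with a Frobenius structure.

\begin{nlem} The algebras $U$ and $U(\mf{n})$ have Frobenius structures which are respected by $\mathrm{Fr}$. The first agrees with that of $\mf{B}$ in the degrees $\alpha_i$, and $Z(U(\mf{n}))=\tD$. \end{nlem}

\begin{proof}
Let $|\beta|\ge2$, and let $j$ be the inclusion of the complement of the main diagonal in $X_\beta$. We claim that $\mc{F}(U)_\beta$ is recovered from its restriction by
\[
j_!\ \text{ if }\beta\in\zee\delta,\qquad j_*\ \text{ if }\beta\in\zee\alpha_i,\qquad j_{!*}\ \text{ otherwise.}
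\]
The first case is Theorem \ref{kempf}. In the second, the dual of $U_i$ is a polynomial ring, so the costalks vanish. In the third, $U_\beta$ has no indecomposables, and by Proposition \ref{pbw}(1) it has no primitive elements. By factorization, a Frobenius structure in lower degrees gives one on the complement, and this extends uniquely. So we obtain one on $U$ by induction.

By Proposition \ref{pbw}(2), $U(\mf{n})$ is the quotient of $U$ by the ideal generated by the $E_i$. So $\mathrm{Fr}$ is universal among morphisms from $U$ to Hopf algebras with degrees in $nQ$. This property is preserved by $\phi^*$, and the structure descends to $U(\mf{n})$.

Fix $N$, and let $\mf{n}_{>N}$ be the sum of the root spaces of height greater than $N$. The algebra $U(\mf{n}/\mf{n}_{>N})$ agrees with $U(\mf{n})$ in the degrees $n\alpha$ with $|\alpha|\le N$. In higher degrees its sheaf is obtained by $j_{!*}$. So it too has a Frobenius structure. Remove its root spaces one at a time, from the top down, by Proposition \ref{mult}(3). In the degrees just mentioned we get
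\begin{equation}\label{Zn}
Z(U(\mf{n}))=\prod_{\alpha\in R_+}\prod_{r=1}^{m(\alpha)}(1-c_{\alpha,r}e^{-n\alpha})
\end{equation}
for certain $c_{\alpha,r}\in\C^*$. We show that these all equal $1$.

For $\alpha=\alpha_i$, Proposition \ref{mult}(2) and (P3) in rank one show that the coefficient of $e^{-n\alpha_i}$ in $Z(U)$ is $q^{-1}-c_{\alpha_i,1}$. The stalk in this degree consists of two lines, $\Tor_2$ and $\Tor_1$. It is also the cohomology of the open stratum. That cohomology has $H^*(\mathbb{G}_m)$ as a tensor factor, by the Leray--Hirsch theorem for the scaling action and the class $d\log\Disc$. So the eigenvalue on $\Tor_1$ is $q$ times that on $\Tor_2$, and $c_{\alpha_i,1}=1$.

If $\alpha$ is a root which is not simple, then $(\alpha,\alpha)\ne2|\alpha|$. So $H_*(\mf{n})$ vanishes in degree $n\alpha$, by the theorem of Garland and Lepowsky \cite{gale}. The coefficient of $e^{-n\alpha}$ is thus zero both in \eqref{Zn} and in $\tD$. By induction on the height, $\sum_rc_{\alpha,r}=m(\alpha)$ in $\zee[\C^*]$, as required.
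\end{proof}

\spoint\label{ctid} We can now evaluate the constant term.

\begin{nprop} We have $\ct(\tD\Z)=\mf{k}^{-1}$, where $\mf{k}$ is a product of the form \eqref{k} with $|\epsilon_{i,k}|=1$. Each $q^{-1}\epsilon_{i,k}$ occurs in the coefficient of $e^{-k\delta}$ in $\Z$. \end{nprop}

\begin{proof}
By Proposition \ref{mult}(2) and Lemma \ref{frobU}, the algebra $\mf{u}$ has a Frobenius structure and $Z(U)=\tD\,Z(\mf{u})$. Suppose $\mf{u}_{k-1}$ has inherited one. The map $\mf{u}_{k-1}\to\mf{B}$ respects it, since it does so on generators. So $V_k$ is $\phi$-stable, and Proposition \ref{mult}(3) applies. Denote the $d_k$ normalized eigenvalues on $V_k$ by $q^{-1}\epsilon_{i,k}$. Letting $k$ grow and using \eqref{spec}, we obtain
\[
Z(U)=\tD\;\mf{k}\;\Z .
\]
By Theorem \ref{kempf}, the constant term of the left side is $1$.

On $X_{k\delta}$ there is an exact sequence $0\to V_k[1]\to\mc{F}(\mf{u}_{k-1})\to\mc{B}^0\to0$. As $\mf{u}_{k-1}$ has no indecomposables of degree $k\delta$, it shows that $V_k$ is a quotient of $H^{-2}(\mc{B}^0_{k\delta})_0$. The remaining assertions follow from (P1).
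\end{proof}

\section{The Frobenius Eigenvalues}

We return to $\Fq$, and identify the $\epsilon_{i,k}$ by a recursion of Kazhdan--Lusztig type.

\tpoint{Sums over the multiplicative group}\label{Rlem} Let $X_\beta^\circ\subset X_\beta$ be the locus where all $f_i(0)\ne0$. Define unipotent operators, which commute with translation by $n\Lambda+\zee\delta$, by
\[
\ms{Z}e^\lambda=\Z_\lambda,\qquad \ms{R}e^\lambda=\sum_\beta\,[R\Gamma_c(X_\beta^\circ,\mc{B}^\lambda_\beta)]\,e^{\lambda-\beta}.
\]
If $D\in X_\gamma$ is near the origin and $D'$ avoids $0$, then $F^\lambda(D+D')=\pm F^\lambda(D)F^{\lambda-\gamma}(D')u$. Here $u$ is a unit which equals $1$ when $D$ is the origin. Stratifying $X_\beta$ by the multiplicity at $0$, we therefore obtain from (P2)
\begin{equation}\label{RZ} \ms{R}\ms{Z}=\ov{\ms{Z}}. \end{equation}

\begin{nlem} Let $\ms{B}_i=\ov{\ms{S}}_i\ms{S}_i^{-1}$. Then $\ms{B}_i\ms{R}$ and $\ms{R}\ms{B}_i$ are $i$-finite, and $\tau_i\ms{B}_i\ms{R}=\ms{R}\ms{B}_i\tau_i$. \end{nlem}

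\begin{proof}
We drop the index $i$. By (P3), the operator $\ms{SZ}$ commutes with $\ms{r}$, hence is $i$-finite. It also differs from $1$ only in degrees outside $\zee\alpha_i$, so its inverse has the same properties. By \eqref{RZ}, so does $\ms{M}=\ov{\ms{S}}\ms{R}\ms{S}^{-1}=\ov{\ms{SZ}}\,(\ms{SZ})^{-1}$. Now
\[
\ms{BR}=\ms{S}^{-1}\ms{M}\ms{S},\qquad \ms{RB}=\ov{\ms{S}}^{-1}\ms{M}\ov{\ms{S}}.
\]
Thus $(1-q^{-1}y)\ms{BR}$ and $(1-qy)\ms{RB}$ are $i$-finite.

Consider the anti-involution which exchanges the matrix entry from $\lambda$ to $\mu$ with the entry from $-\mu-2\rho$ to $-\lambda-2\rho$. It fixes $\sigma$. It also fixes $\ms{R}$, because inverting the roots of the $f_i$ transforms $F^\lambda$ into $\pm F^{\beta-\lambda-2\rho}$ on $X^\circ_\beta$. So it exchanges $\ms{BR}$ and $\ms{RB}$. Each of these therefore becomes $i$-finite on multiplication by either of our two factors, hence on multiplication by $q-q^{-1}$. This is not a zero divisor in $\zee[\C^*]$, which proves the first claim. Finally, by \eqref{rS},
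\[
\ov{\ms{S}}\tau\ms{BR}=\ms{rMS}=\ms{MrS}=\ms{M}\ov{\ms{S}}\tau=\ov{\ms{S}}\ms{RB}\tau,
\]
and $\ov{\ms{S}}$ is injective on $i$-finite sums.
\end{proof}

\tpoint{Gaussian terms}\label{gauss} For $w\in W$ and $\lambda\in\Lambda$ let
\[
\Gamma(w,\lambda)=\prod_{\beta\in R_+\cap w^{-1}R_-}\g_{(\lambda+\rho,\beta)}\ \in\ \C^*/q^{\zee}.
\]
Call a term $ce^\mu$ in the image of $e^\lambda$, with $c\in\C^*$, \emph{Gaussian} if there is $w\in W$ with
\[
w(\lambda+\rho)\equiv\mu+\rho\pmod{nQ}\qquad\text{and}\qquad c\equiv\Gamma(w,\lambda).
\]
Since $\g_a\g_{-a}\in q^\zee$, the function $\Gamma$ is a cocycle, and Gaussian terms are closed under composition and inversion. The bar involution preserves them, and all terms of $\ms{B}_i$ and $\tau_i$ are Gaussian.

\begin{nprop} All terms of $\Z=\ms{Z}e^0$ are Gaussian. \end{nprop}

\begin{proof}
Let $\mc{O}$ be the set of $\lambda$ with $\lambda+\rho\in W\rho+nQ+\zee\delta$. Let $\ms{R}'$ and $\ms{Z}'$ be the sums of the non-Gaussian terms of $\ms{R}$ and $\ms{Z}$ with source in $\mc{O}$. By \eqref{RZ}, $\ov{\ms{Z}}-\ms{Z}=(\ms{R}-1)\ms{Z}$. By (P1), nothing cancels on the left except the identity. Induction on the height now shows that $\ms{Z}'$ and $\ms{R}'$ first become non-zero at the same height, and that they are non-zero in the same entries there.

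Suppose this happens, and let $\beta$ be a degree of minimal height in $\ms{R}'$. Lemma \ref{Rlem} gives $\tau_i\ms{B}_i\ms{R}'=\ms{R}'\ms{B}_i\tau_i$. So $\ms{R}'\ms{B}_i$ has a term of degree $s_i\beta$, and $|s_i\beta|\ge|\beta|$ for all $i$. Hence $\beta=k\delta$. The same identity shows that the part of $\ms{R}'$ of degree $k\delta$ commutes with every $\tau_i$. It is therefore non-zero at every point of $\mc{O}$. In particular the stalk of $\mc{B}^0_{k\delta}$ has a non-Gaussian eigenvalue.

This stalk is the sign-isotypic part of the stalk of an intersection complex on the space of ordered roots. That complex is invariant under translation of the line, so we may put one root of $f_1$ at $0$. Taking the sign-isotypic part for the remaining roots only gives the stalk of $\mc{B}^{-\alpha_1}_{k\delta-\alpha_1}$, up to a shift. So the first stalk is a direct summand of the second. Their normalizations differ by $\g_1=\Gamma(s_1,0)$. By (P1), $\ms{Z}'$ then has a term of degree $k\delta-\alpha_1$, contrary to minimality.
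\end{proof}

\spoint\label{eps} Let $g=\gcd(n,h)$. For $r\in\zee/g$, let $G_r$ be the product of the $\g_a$ over all $a\in\zee/n$ with $a\equiv r\pmod g$.

\begin{nlem} For each $\epsilon=\epsilon_{i,k}$ there is $\nu\in Q_o$ such that
\begin{equation}\label{J}
\epsilon\equiv\prod_{\alpha\in R_{o,+}}G_{|\alpha|}^{\,(\alpha,\nu)}\pmod{q^\zee}.
\end{equation}
We have $\epsilon=1$ if $R_o$ is of type $A$, or $n$ is odd, or $g\le2$.
\end{nlem}

\begin{proof}
By Propositions \ref{ctid} and \ref{gauss}, $\epsilon\equiv\Gamma(w,0)$ for some $w$ in the stabilizer $W'$ of $\rho$ modulo $nQ+\zee\delta$. On $W'$ the function $\Gamma(\cdot,0)$ is a homomorphism.

Translation by $\nu\in Q_o$ adds $h\nu$ to $\rho$ modulo $\zee\delta$. So the image of $w$ in $W_o$ fixes $\rho$ modulo $gQ_o$. Point stabilizers in an affine Weyl group are generated by reflections, so this image is a product of reflections $s_\alpha$ with $g$ dividing $|\alpha|$. Each of these lifts to a reflection $s_\beta\in W'$ with $n$ dividing $|\beta|$. We have $\Gamma(s_\beta,0)=1$, since $-s_\beta$ pairs off the inversions other than $\beta$ and negates their heights modulo $n$. We may thus assume that $w$ is the translation by $(n/g)\nu$ for some $\nu\in Q_o$. After possibly changing the sign of $\nu$, its inversions are $(n/g)(\alpha,\nu)$ consecutive roots $\alpha+j\delta$ for each $\alpha\in R_o$ with $(\alpha,\nu)>0$. Since $G_{-r}\equiv G_r^{-1}$, this gives \eqref{J}.

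If $2r=0$ in $\zee/g$, then $G_r$ is congruent to $1$ or to $\g_{n/2}$. Otherwise the classes $\pm r$ together contribute $G_r^{(\xi_r,\nu)}$, where $\xi_r$ is the sum of all $\alpha\in R_o$ with $|\alpha|\equiv r$. There are no such classes if $g\le2$. In type $A$, the vector $\xi_r$ is fixed by the cyclic permutation of the coordinates, so it is zero. Outside type $A$, the Coxeter element has an eigenvalue of odd order only for $E_6$. So for odd $n$ we need only consider $E_6$ with $g=3$. There $\xi_r$ is fixed by the reflections in the roots of height divisible by $3$. These form a system $A_2^3$ of full rank, so again $\xi_r=0$.

In all the stated cases, then, $\epsilon$ lies in $q^\zee$ or in $\g_{n/2}q^\zee$. As $|\epsilon|=1$ and $|\g_{n/2}|=q^{-1/2}$, we get $\epsilon=1$.
\end{proof}

\section{Proof of Main Theorem}

\spoint\label{main} We now assemble the pieces.

\begin{nthm} With $\mf{k}$ as in \eqref{k}, where the $\epsilon_{i,k}$ have absolute value $1$ and satisfy Lemma \ref{eps}, we have
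\begin{equation}\label{closed}
\Z=\frac{1}{\mf{k}\,\tD}\sum_{w\in W}(-1)^{l(w)}e^{n(w\rho-\rho)}\,(w\star1)
\qquad\text{and}\qquad \W(1)=\tm\;\mf{k}\;\tD_q\;\Z .
\end{equation}
\end{nthm}

\begin{proof}
The series $\Z$ is invariant by (P3), so $\tD\Z=\ct(\tD\Z)\,\N$ by Lemma \ref{inv}. Proposition \ref{ctid} gives $\ct(\tD\Z)=\mf{k}^{-1}$, which is the first formula. The second follows from \eqref{cs}.
\end{proof}

As a check, take $R_o=A_{h-1}$ with $n\mid h$. The coefficient $a(T,\dots,T)$ is then the Jacobi sum $\sum\chi(u_1\cdots u_h)^{-1}$ over the projective hyperplane $\sum u_j=0$. It equals $q^{-1}(-q\g_{-1})^h$. So $e^{-\delta}$ has coefficient $q^{-1}$ in $\Z$. Its coefficient in $\N/\tD$ is $0$, and the difference is supplied by the first factor of $\mf{k}$.

\tpoint{The global series}\label{global}

\begin{ncor} The global axiomatic series over $\Fq(T)$ is $\Z^{gl}=\ov{\N}/(\,\ov{\mf{k}}\,\tD)$. It continues meromorphically to the region $|e^{-\delta}|<1$ of the torus with coordinates $e^{-\alpha_i}$. \end{ncor}

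\begin{proof}
The formula follows from (P2) and \eqref{closed}. On a compact subset of the region, the $e^{-\beta}$ with $\beta\in R_+$ are bounded. The products $\ov{\mf{k}}$, $\tD$ and $\Pi=\prod_{\beta\in R_+}(1-qe^{-n\beta})$ converge absolutely and uniformly there. By \eqref{shape}, $|\Pi\,\ov{\N}_w|\le C^{\,l(w)+1}|e^{w\rho-\rho}|$ for a constant $C$. The coefficient of $\delta$ in $\rho-w\rho$ grows quadratically with $l(w)$, while its component in $Q_o$ grows linearly. Hence $\sum_w\Pi\,\ov{\N}_w$ converges uniformly to a holomorphic function.
\end{proof}

\end{document}
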